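# Congruences to supercuspidal automorphic forms on Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(G,X)$ be a Shimura datum whose center has equal $\mathbb Q$-rank and $\mathbb R$-rank, and let $p$ be any prime. We show that every system of Hecke eigenvalues in the Betti or coherent cohomology of the Shimura variety is congruent, modulo any power of $p$, to a space of cusp forms that are supercuspidal at $p$. These forms have the same tame level and a weight fixed in advance. For data of Hodge type the same holds for torsion classes. This carries the theorem of Fintzen and Shin beyond groups that are compact at infinity. The main step is that the big Hecke algebra acts faithfully on the Iwasawa-torsion-free quotient of completed homology in the middle degree.

## Introduction

Congruences allow one to pass from automorphic forms with a convenient local component to all automorphic forms. Generalizing [Sch18, §7], Fintzen and Shin [FS21] showed that if $G(\mathbb R)$ is compact modulo center, then all automorphic forms on $G$ are congruent modulo $p^m$ to forms that are supercuspidal at $p$. An appendix by Beuzart-Plessis removed their restriction on $p$.

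Compactness is essential to that argument, because it makes the space of forms an exact functor of the coefficients. For other groups one can still change coefficients in cohomology, but the congruence obtained may involve only torsion classes. In this paper we produce congruences with cusp forms in characteristic zero on Shimura varieties of every type.

**Global results**

Let $(G,X)$ be a Shimura datum of dimension $d\ge1$. As in the density theorem of [FS21], assume that the center of $G$ has the same $\mathbb Q$-rank and $\mathbb R$-rank. This holds for data of Hodge type and for adjoint data, including those of types $E_6$ and $E_7$. Fix a tame level $U^p$, hyperspecial outside a finite set $S\ni p,\infty$. Let $\mathbb T^S$ be the abstract Hecke algebra over $\mathbb Z_p$ away from $S$. Write $Y_U$ for the Shimura variety of level $U^pU$.

An *omni-supercuspidal type of level $p^n$* is a compact open subgroup $U_n\subset G(\mathbb Q_p)$ together with a smooth surjection $\lambda_n:U_n\to\mathbb Z/p^n$ such that, for each character $\chi\ne1$, every irreducible representation containing $\chi\circ\lambda_n$ is supercuspidal. For every $p$ and $n$ such types exist with $U_n$ arbitrarily small [FS21, Appendix D]. Fix a sequence of them with $U_n$ shrinking to $1$. Let $u\in U_n$ act on
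$$A_n=\mathbb Z_p[z]/(1+z+\dots+z^{p^n-1})$$
by $z^{\lambda_n(u)}$. Fix a nonzero algebraic representation $V$ of $G$ over $\mathbb Q_p$, for instance the trivial one. Put
$$H_n(V)=H^d(Y_{U_n},V\otimes_{\mathbb Z_p}A_n),$$
and let $\mathbb T_n(V)$ be the image of $\mathbb T^S$ in the endomorphisms of this $\mathbb Q_p$-vector space. Only cuspidal representations that are supercuspidal at $p$ contribute to $H_n(V)$ (Lemma 1.2.1).

A *classical eigensystem* is a homomorphism $\theta:\mathbb T^S\to\mathbb C_p$ that occurs, at some level $U$ and in some degree, in one of the following:

- $H^i(Y_U,V')$ or $H^i_c(Y_U,V')$, for an algebraic representation $V'$;
- the coherent cohomology of the canonical or subcanonical extension of an automorphic vector bundle.

Eisenstein classes and forms of irregular weight are allowed. For torsion classes we use the following condition.

> **(H)** The datum embeds in a Siegel datum, and $U^p$ maps into a principal congruence subgroup of level at least $3$ and prime to $p$.

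Write $\widetilde H^i_c(\mathbb Z/p^m)=\varinjlim_U H^i_c(Y_U,\mathbb Z/p^m)$.

**Theorem A** (Theorem 3.2.1). *Let $p$ be any prime and $m\ge1$.*

1. *If $\theta$ is a classical eigensystem, then $\theta \bmod p^m$ factors through $\mathbb T_n(V)$ for all large $n$.*
2. *Assume (H). If $B\subset\widetilde H^i_c(\mathbb Z/p^m)$ is a finite Hecke submodule, then $\mathbb T^S$ acts on $B$ through $\mathbb T_n(V)$ for all large $n$.*
3. *Assume (H). Every eigensystem in $H^i(Y_U,\overline{\mathbb F}_p)$ or $H^i_c(Y_U,\overline{\mathbb F}_p)$ is the reduction of the eigensystem of a cusp form in $H_n(V)\otimes\mathbb C_p$, for all large $n$.*

As in [FS21], parts (1) and (2) are congruences with a space of forms. In general they cannot be realized by a single eigenform; see Remark 3.2.2.

Let $\mathbb T^S(U^p)$ be the closure of the image of $\mathbb T^S$ in $\prod_\theta\mathbb C_p$, where $\theta$ runs over all classical eigensystems. Put $\widetilde H=\varprojlim_U H^d(Y_U,\mathbb Z_p)$, with the limit taken along trace maps. This is the completed Borel–Moore homology in degree $d$. Its *generic part* $\widetilde H^{\rm gen}$ is its quotient by the torsion submodule over the Iwasawa algebra of a small open subgroup.

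**Theorem B** (Theorem 3.1.1).

1. *The algebra $\mathbb T^S(U^p)$ acts faithfully on $\widetilde H^{\rm gen}$.*
2. *The eigensystems of cusp forms of tame level $U^p$ that are supercuspidal at $p$ and cohomological for the fixed $V$ are Zariski dense in $\operatorname{Spec}\mathbb T^S(U^p)$.*
3. *Under (H), $\mathbb T^S(U^p)$ is the completed Hecke algebra of $\bigoplus_{i,m}\widetilde H^i_c(\mathbb Z/p^m)$. In particular that algebra is reduced and has no $p$-torsion.*

Emerton and Paškūnas [EP20] proved the density of supercuspidal points for definite unitary groups, and [FS21] extended it to groups compact at infinity. Their method, based on capture, needs completed homology to be projective. On a Shimura variety one usually arranges this by localizing at a maximal ideal for which the cohomology lies in the middle degree, as in Chojecki's work on crystalline points [Cho12]. We impose no such condition.

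Pan [Pan26] recently proved a density theorem for algebraic vectors in the rational middle-degree completed cohomology of Hilbert modular varieties. It builds on the vanishing theorem of Lan and Pan [LP26], which is close in spirit to Theorem B(1) but is not used here. Under (H), Scholze [Sch15] approximates torsion classes by holomorphic forms of unbounded weight, with no condition at $p$. His theorem is our only input on torsion classes.

**Hasse invariants**

Let $\omega$ be the log canonical bundle of a toroidal compactification. At infinite level it is the pullback, under the Hodge–Tate period map, of the anticanonical bundle of a flag variety. Choose sections $s_0,\dots,s_d$ of the latter with no common zero, and define a metric by $\max_j|s_j|=1$.

**Theorem C** (Theorem 2.2.2). *There are an integer $\nu\ge1$ and sections $h_0,\dots,h_d$ of $\omega^{\nu}$, at a finite level, such that $|h_j-s_j^\nu|\le|p|$ everywhere.*

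For Hodge type, such sections go back to the substitutes for the Hasse invariant in [Sch15]. In general, perfectoidness at infinite level has been established for large $p$ [Nat26]. We avoid it by using a semiampleness theorem of Witaszek.

**From the Hasse invariants to the global results**

Let $t$ be a limit of Hecke operators that kill the supercuspidal forms.

First, $t$ kills $\widetilde H^{\rm gen}$. This forces $t$ to have small rank on $H^d(Y_K,V'\otimes W^{\otimes r})$, for a fixed representation $W$ and large $r$, uniformly in $V'$.

Next, suppose that $t$ does not kill some holomorphic cusp form. We multiply this form by many forms that are Hecke invariant modulo $p^m$. This shows that the rank of $t$ is a proportion of the dimension that is bounded below independently of $r$, a contradiction.

So $t$ kills all holomorphic cusp forms, and a Čech argument handles the remaining eigensystems.

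**What is not proved**

The natural scope of Theorem A is every group with discrete series at infinity. Section 1 applies in that generality, but §2 needs an algebraic variety, and we do not settle groups such as the split $G_2$. Outside (H) we treat only classes in characteristic zero.

## Guide for the reader

Sections 1 and 2 can be read independently, apart from the representation $W$ fixed in §1.3. The heart of the paper is the contrast between Propositions 1.3.2 and 2.4.1. A reader who grants these and Propositions 1.2.2 and 2.3.1 can go directly to §3.

## Notation and Conventions

We fix an isomorphism $\mathbb C_p\simeq\mathbb C$ and a compatible system of $p$-power roots of unity. Levels $U\subset G(\mathbb Q_p)$ are always such that $U^pU$ is neat. By the assumption on the center, the tower above $Y_U$ is a $U$-torsor. Analytic spaces are Berkovich spaces, and $\mathscr H(x)$ is the completed residue field at $x$.

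Let $\widehat{\mathbb T}$ be the profinite completion of $\mathbb T^S$. It acts continuously on every Hecke module that is finitely generated over $\mathbb Z_p$, and hence on scalar extensions and limits of such modules. The involution induced by $g\mapsto g^{-1}$ is written $t\mapsto t^\vee$.

## 1. The generic part of completed homology

### 1.1. Hecke operators on a finite complex

Let $K\subset G(\mathbb Q_p)$ be a uniform open subgroup. Put $K_j=K^{p^j}$ and $\Lambda=\mathbb Z_p[[K]]$. The ring $\Lambda$ is a Noetherian domain [DDMS99, Ch. 7], and we write $Q$ for its skew field of fractions.

A triangulation of the Borel–Serre compactification gives a bounded complex $(C^\bullet,\partial)$ of finite free right $\Lambda$-modules such that
$$H^i(Y_K,E)=H^i(C^\bullet\otimes_\Lambda E)$$
for all continuous coefficient modules $E$ of finite type. Each $T\in\mathbb T^S$ is induced, for all $E$ at once, by a chain map $T^\bullet$; see [Han17, §2.1]. Moreover $H^d(C^\bullet)=\widetilde H$.

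Let $\Gamma$ be the closure of the set of pairs $(T,T^\bullet)$ in the compact space $\widehat{\mathbb T}\times\operatorname{End}(C^\bullet)$. It surjects onto $\widehat{\mathbb T}$. If $(t,t^\bullet)\in\Gamma$, then $t^\bullet$ induces $t$ on cohomology. This follows by continuity for finite $E$, and then by passing to limits.

**Definition 1.1.1.** Let $J_{\rm gen}\subset\widehat{\mathbb T}$ be the annihilator of $\widetilde H^{\rm gen}$.

This ideal does not depend on $K$, since shrinking $K$ multiplies all ranks by the index.

### 1.2. Supercuspidal forms detect the generic part

**Lemma 1.2.1.** *Only cuspidal representations that are supercuspidal at $p$ contribute to $H_n(V)$. This space is a semisimple Hecke module and lies in the image of compactly supported cohomology.*

*Proof.* We have $A_n\otimes\mathbb C_p=\bigoplus_{\chi\neq1}\chi\circ\lambda_n$. By Franke's theorem [Fra98, Thm. 18], $H_n(V)\otimes\mathbb C$ is computed by the relative Lie algebra cohomology of the automorphic forms that transform under $U_n$ by these characters.

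Under $G(\mathbb Q_p)$, such a form generates a quotient of $\text{c-ind}_{U_n}^{G(\mathbb Q_p)}(\chi\circ\lambda_n)$, whose proper Jacquet modules vanish [FS21, Appendix D]. So all its constant terms vanish. The last sentence of the lemma holds for cuspidal cohomology in general [Bor81]. ∎

The next statement adapts the capture argument of [EP20] to a complex.

**Proposition 1.2.2.** *Suppose that $t_n\in\widehat{\mathbb T}$ kills $H_n(V)$, for $n$ in an infinite set. Then every cluster point of $(t_n)$ lies in $J_{\rm gen}$.*

*Proof.* For large $n$ put $E_n=\operatorname{Ind}_{U_n}^K(V\otimes A_n)$, so that $H_n(V)=H^d(Y_K,E_n)$.

We first show that the annihilators of the $E_n$ tend to $0$ in $\Lambda$. Fix $j$ and a $K$-stable lattice $V^+\subset V$. Take $n\geq j$ so large that $U_n$ lies in $K_j$ and acts trivially on $V^+/p^j$. Since $A_n/(z-1)=\mathbb Z/p^n$, the module $\operatorname{Ind}_{U_n}^K(V^+/p^j)$ is a quotient of a lattice in $E_n$. It contains $(\mathbb Z/p^j)[K/K_j]$. So an element of $\Lambda$ that kills $E_n$ vanishes in this group ring.

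Now choose $(t_n,t_n^\bullet)\in\Gamma$. A given cluster point $t$ of $(t_n)$ lifts to a cluster point $(t,t^\bullet)$ of these pairs. Let $x\in C^d$ be a cocycle, and let $\zeta:C^d/\partial C^{d-1}\to\Lambda$ be $\Lambda$-linear.

For each $v\in E_n$, the element $t_n^\bullet x\otimes v$ is a coboundary. Applying $\zeta\otimes1$ gives $\zeta(t_n^\bullet x)v=0$. Hence $\zeta(t_n^\bullet x)\to0$, and so $\zeta(t^\bullet x)=0$.

A finitely generated torsion-free $\Lambda$-module embeds in a free one. As $\zeta$ was arbitrary, the class of $t^\bullet x$ is torsion. ∎

**Remark 1.2.3.** Nothing in §1 uses the complex structure. If $G(\mathbb R)$ is compact modulo center, then $d=0$ and $\widetilde H$ is free, so $J_{\rm gen}$ kills all automorphic forms. Proposition 1.2.2 then recovers the density of supercuspidal points proved in [FS21].

### 1.3. An upper bound for ranks

Fix a closed embedding $G\subset\mathrm{SL}(W')$ over $\mathbb Q_p$, and put $W=\mathbf 1\oplus W'$. Every irreducible algebraic representation occurs in a positive tensor power of $W'$. Hence every algebraic representation is a direct summand of $W^{\otimes r}$ for large $r$.

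**Lemma 1.3.1.** *Let $0\ne a\in\Lambda$ and $\epsilon>0$. For all large $r$, and for every finite-dimensional continuous representation $V'$ of $K$ over $\mathbb Q_p$,*
$$\dim\ker(a\mid V'\otimes W^{\otimes r})\le\epsilon\dim(V'\otimes W^{\otimes r}).$$

*Proof.* We may assume that the image $\bar a$ of $a$ in $\mathbb F_p[[K]]$ is nonzero. Put $g=\dim G$ and $F_j=\mathbb F_p[K/K_j]$.

We begin with an estimate of the kind introduced in [Har79]. The graded ring of $\mathbb F_p[[K]]$ is $\mathbb F_p[x_1,\dots,x_g]$ [DDMS99, Thm. 7.24]. The graded module of $F_j/\bar aF_j$ is a quotient of $\mathbb F_p[x]/(x_1^{p^j},\dots,x_g^{p^j},\operatorname{gr}\bar a)$. Counting the monomials not divisible by the leading monomial of $\operatorname{gr}\bar a$ gives
$$\dim\ker(\bar a\mid F_j)\le\deg(\operatorname{gr}\bar a)\,p^{-j}\dim F_j .$$
Fix $j$ such that the right side is at most $\frac\epsilon2\dim F_j$.

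Call a finite $\mathbb F_p[[K]]$-module *$\rho$-free* if it is filtered by copies of $F_j$ and of the trivial module, with the trivial pieces making up at most a proportion $\rho$ of the dimension. Since $K$ is pro-$p$, every module is $1$-free, and the tensor product of $F_j$ with any module is $0$-free. It follows that the tensor product of a $\rho$-free module and a $\rho'$-free module is $\rho\rho'$-free.

Regular functions on $G$ are dense in the continuous functions on $K$. So some finite-dimensional subrepresentation of $\mathbb Q_p[G]$ has a lattice whose reduction contains $F_j$. Therefore some $W^{\otimes r_0}$ has a lattice with $\rho$-free reduction, where $\rho<1$.

For large $r$, it follows that $V'\otimes W^{\otimes r}$ has a lattice with $\frac\epsilon2$-free reduction, whatever $V'$ is. The dimension of a kernel can only grow under reduction, and it is subadditive in filtrations. The lemma follows. ∎

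**Proposition 1.3.2.** *Let $t\in J_{\rm gen}$ and $\epsilon>0$. For all large $r$ and every $V'$ as above,*
$$\operatorname{rank}\big(t\mid H^d(Y_K,V'\otimes W^{\otimes r})\big)\le\epsilon\dim(V'\otimes W^{\otimes r}).$$

*Proof.* Choose $(t,t^\bullet)\in\Gamma$ and bases of the $C^i$, so that maps become matrices acting on the left. Let $e$ be the rank of $C^d$.

Since $t^\bullet$ is zero on $H^d(C^\bullet\otimes Q)$, there are matrices $\phi,\psi$ over $Q$ with $t^d=\partial\phi+\psi\partial$. Write $\phi=\phi_0b^{-1}$ and $\psi=a^{-1}\psi_0$, where $\phi_0,\psi_0$ are matrices over $\Lambda$ and $a,b\in\Lambda$ are nonzero. Then
$$a\,t^d\,b=a\,\partial\phi_0+\psi_0\,\partial\, b .$$

Let $E=V'\otimes W^{\otimes r}$. If a cocycle $x\in E^e$ has the form $by$, then $a(t^dx-\partial\phi_0y)=0$. The cocycles of this form have codimension at most $e\dim\ker(b\mid E)$ among all cocycles. So the rank of $t$ is at most
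$$e\dim\ker(b\mid E)+e\dim\ker(a\mid E)\le2e\dim\ker(ab\mid E).$$
Now apply Lemma 1.3.1 to $ab$. ∎

## 2. Construction and use of Hasse invariants

### 2.1. Automorphic vector bundles

Let $P=MN\subset G_{\mathbb C_p}$ be the stabilizer of the Hodge filtration, and let $\delta$ be the character $\det\operatorname{Lie}N$ of $M$.

Fix a level $U_0$ and a smooth projective toroidal compactification $\overline Y_{U_0}$. For $U\subset U_0$, let $\overline Y_U$ be its normalization in $Y_U$, with reduced boundary $D$. Let $\mathrm{pr}:\overline Y_U\to Y_U^*$ be the map to the minimal compactification.

A representation $\tau$ of $M$ gives a canonically extended automorphic bundle $\mathcal E_\tau$, and $\omega=\mathcal E_\delta$. The cohomology of $\mathcal E_\tau$ and of $\mathcal E_\tau(-D)$ is unchanged by refining the cone decomposition. These objects and the Hecke operators are defined over number fields. Put
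$$\mathcal M(U,\tau)=H^0(\overline Y_U,\mathcal E_\tau),\qquad \mathcal S(U,\tau)=H^0(\overline Y_U,\mathcal E_\tau(-D)).$$

We use the following known facts.

**(F1)** The bundle $\omega$ is the pullback of an ample line bundle on $Y_U^*$ [Mum77, Prop. 3.4]. Moreover $R^i\mathrm{pr}_*\mathcal E_\tau(-D)=0$ for $i>0$ [Lan16, §4.2].

**(F2)** For an algebraic representation $V'$ of $G$, holomorphic $d$-forms give a Hecke-equivariant injection $\mathcal S(U,V'^N\otimes\delta)\hookrightarrow H^d(Y_U,V')$. The dual BGG spectral sequence computes $H^*_c(Y_U,V')$, Hecke-equivariantly, from the cohomology of bundles $\mathcal E_\tau(-D)$. See [Fal83], [Har90] and [Lan16, §2.3].

**(F3)** Let $\mathscr F\!\ell$ be the flag variety of the parabolic opposite to $P$, and let $\mathcal W_\tau$ be its homogeneous bundle attached to $\tau$. Thus $\mathcal W_\delta$ is the anticanonical bundle. On $\overline Y_\infty=\varprojlim\overline Y_U$ there are a period map $\pi:\overline Y_\infty\to\mathscr F\!\ell$ and tensor-compatible isomorphisms
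$$\mathcal E_\tau\otimes\widehat{\mathcal O}\simeq\pi^*\mathcal W_\tau ,$$
all equivariant for $U_0$. On the open part $Y_\infty$ they are compatible with $G(\mathbb A^{\infty,p})$, which acts trivially on $\mathscr F\!\ell$. This holds for every Shimura datum by [DLLZ23]; see [BP21, §4.4] and [RC22, §4].

Let $\Omega/\mathbb C_p$ be complete and algebraically closed. By (F3), a form $f$ has a value $f(y)\in\mathcal W_{\tau,\pi(y)}$ at each $y\in Y_\infty(\Omega)$. For a double coset $T$ we have
$$(Tf)(y)=\sum_if(y_i),\qquad \pi(y_i)=\pi(y), \tag{2.1.1}$$
where the finitely many points $y_i\in Y_\infty(\Omega)$ depend only on $T$ and $y$.

Give $\mathcal W_\delta$ the metric with $\max_j|s_j|=1$. Give $\mathcal W_\tau$ any continuous metric, and give its twists by powers of $\delta$ the product metric. Pull these metrics back to the compact space $\overline Y_\infty$. By (2.1.1), Hecke operators have norm at most $1$ for the supremum norm. As they are defined over a finite extension of $\mathbb Q_p$, the ring $\widehat{\mathbb T}$ acts on $\mathcal S(U,\tau)$.

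**Definition 2.1.2.** Let $J_{\rm hol}\subset\widehat{\mathbb T}$ be the common annihilator of all the $\mathcal S(U,\tau)$.

### 2.2. Approximation at finite level

**Lemma 2.2.1.** *Let $v$ be a global section of $\mathcal W_\tau$, and let $\epsilon>0$. For every small enough $U$ and every point $x$ of $\overline Y_U$, there is a section $\sigma$ of $\mathcal E_\tau$ on a neighborhood of $x$ such that $|\sigma-v|<\epsilon$ above that neighborhood.*

*Proof.* Cover $\overline Y_{U_0}$ by finitely many affinoids on which $\mathcal E_\tau$ has a basis. Above each of them, the metric and the maximum norm of the coordinates differ by at most a constant factor $c$. Take $U$ so small that
$$\sup_{u\in U}\|uv-v\|<|p|^2c^{-2}\epsilon .$$

Let $\Omega$ be the completed algebraic closure of $\mathscr H(x)$. The group $U$ is transitive on the lifts $y\in\overline Y_\infty(\Omega)$ of $x$. So the coordinates of $v(y)$ vary by less than $|p|^2c^{-1}\epsilon$ as $y$ varies. In particular they move by less than this under the Galois group of $\mathscr H(x)$.

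By Ax's theorem [Ax70], an element of $\Omega$ that the Galois group moves by at most $\Delta$ lies within $|p|^{-2}\Delta$ of $\mathscr H(x)$. Functions defined near $x$ have dense image in $\mathscr H(x)$. We thus find $\sigma$ with $|\sigma-v|<\epsilon$ at all points above $x$. Since $\overline Y_\infty\to\overline Y_U$ is a proper map of topological spaces, the inequality persists above a neighborhood of $x$. ∎

**Theorem 2.2.2.** *There are a level $U'$, an integer $\nu\geq1$, and forms $h_0,\dots,h_d\in\mathcal M(U',\delta^\nu)$ such that $|h_j-s_j^\nu|\le|p|$ on $\overline Y_\infty$. For $U\subset U'$ they define a finite map $h:Y_U^*\to\mathbb P^d$.*

*Proof.* **Step 1. An integral model.** By Lemma 2.2.1 and compactness, we find a level $U'$, a finite affinoid cover $(\mathcal V_\alpha)$ of $\overline Y_{U'}$, and sections $\sigma_{\alpha,j}$ of $\omega$ on $\mathcal V_\alpha$ with $|\sigma_{\alpha,j}-s_j|\le|p|$. After a small perturbation, all of these are defined over a finite extension $L/\mathbb Q_p$. After passing to rational subsets, we may assume that on each $\mathcal V_\alpha$ one of the $\sigma_{\alpha,j}$ has norm $1$ everywhere.

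By Raynaud's theory [BL93], blowing up a projective model in its special fiber and normalizing gives a normal projective flat model $\mathfrak Y$ over $\mathcal O_L$ in which the $\mathcal V_\alpha$ come from formal open subsets. By normality, analytic functions of norm at most $1$ on these subsets and their intersections are integral. Hence the sections of $\omega$ of norm at most $1$ form a line bundle on the formal completion. It algebraizes to a line bundle $\mathcal L$ on $\mathfrak Y$ with generic fiber $\omega$. Modulo $p$, the $\sigma_{\alpha,j}$ glue to global sections that generate $\mathcal L/p$.

**Step 2. Semiampleness.** Witaszek [Wit24] proves that a line bundle on a proper $\mathcal O_L$-scheme is semiample if it is semiample on the generic fiber and on the special fiber. By (F1) and Step 1, this applies to $\mathcal L$. Consequently $\bigoplus_{k\geq0}H^1(\mathfrak Y,\mathcal L^k)$ is finitely generated over a Noetherian ring. So its $p$-power torsion is killed by a single power $p^c$.

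**Step 3. Lifting.** Put $\nu=p^c$. The sections $\sigma_{\alpha,j}^\nu$ glue modulo $p^{c+1}$. The obstruction to lifting the glued section is a torsion class $o\in H^1(\mathfrak Y,\mathcal L^\nu)$. The obstruction to lifting its reduction modulo $p$ is $p^co=0$. Let $h_j$ be such a lift. Then $|h_j-s_j^\nu|\le|p|$.

The $h_j$ have no common zero. By (F1) they are sections of an ample bundle on $Y_U^*$, so $h$ is finite. ∎

From now on all levels lie in $U'$. In characteristic zero this loses no eigensystems, since pullback to a deeper level is injective. Note that
$$|h_j^{k}-s_j^{\nu k}|\le|p|^m\qquad\text{whenever }p^m\mid k. \tag{2.2.3}$$

### 2.3. From higher coherent cohomology to holomorphic forms

With Theorem 2.2.2 available, the following argument is that of Scholze [Sch15, §IV.3] and Pilloni–Stroh [PS16].

**Proposition 2.3.1.** *Every eigensystem $\theta$ in $H^i(\overline Y_U,\mathcal E_\tau(-D))$ or in $H^i_c(Y_U,V')$ extends continuously to $\widehat{\mathbb T}$ and vanishes on $J_{\rm hol}$.*

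*Proof.* By (F2) it suffices to treat coherent cohomology. Put $\mathcal F=\mathrm{pr}_*\mathcal E_\tau(-D)$. For nonempty $I\subset\{0,\dots,d\}$, let $\mathcal V_I\subset Y_U^*$ be the locus where $|h_j|=1$ for all $j\in I$. It is affinoid because $h$ is finite. It is Hecke stable because, in the tower, it is cut out by the conditions $|s_j|=1$.

By (F1), the Čech complex with terms $\mathcal F(\mathcal V_I)$ computes our cohomology, Hecke-equivariantly. Its terms are Banach spaces for the supremum norm, and Hecke operators have norm at most $1$ on them. The coboundaries are closed, since the cohomology is finite-dimensional.

Let $(x_I)$ be a cocycle of norm at most $1$ that represents a nonzero $\theta$-eigenclass. Let $\gamma>0$ be the quotient norm of this class. Write $h_I$ and $s_I$ for the products over $j\in I$, and fix $m$.

Algebraic sections on $\{h_I\neq0\}$ are dense in $\mathcal F(\mathcal V_I)$. So there are $k$ and cusp forms $f_I$ with $\|x_I-f_I/h_I^k\|\le|p|^m$. Multiplying $f_I$ by a power of $h_I$, we may assume $p^m\mid k$. Then (2.2.3) gives $\|x_I-f_I/s_I^{\nu k}\|\le|p|^m$.

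By (2.1.1), Hecke operators commute with division by $s_I$. Therefore
$$\gamma\,|\theta(T)|\le\max\big(|p|^m,\ \max_I\|Tf_I\|\big)\qquad\text{for all }T\in\mathbb T^S .$$
As $m$ is arbitrary, both assertions follow. ∎

### 2.4. A lower bound for ranks

Let $W$ be as in §1.3. The essential point of the next result is that $K$ and $c$ do not depend on $r$.

**Proposition 2.4.1.** *Let $t\in\widehat{\mathbb T}\setminus J_{\rm hol}$. There are a uniform open subgroup $K$ and a constant $c>0$ with the following property. For every $r\ge1$ there is a nonzero algebraic representation $V'$ of $G_{\mathbb C_p}$ such that*
$$\operatorname{rank}\big(t\mid H^d(Y_K,V'\otimes W^{\otimes r})\big)\ge c\dim(V'\otimes W^{\otimes r}).$$

*Proof.* Choose $f\in\mathcal S(U,\tau)$ with $tf\ne0$.

**Step 1. A fiber of the period map.** Let $\eta$ be the Gauss point of $\mathbb P^d$. At each level $K\subset U$, the set $\Xi_K=h^{-1}(\eta)$ is finite. Its points lie over the generic points of $Y_K$, and it meets every connected component. So there are a field $\Omega$ and a point $y_0\in Y_\infty(\Omega)$ above $\eta$ with $(tf)(y_0)\neq0$. Put
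$$\xi=\pi(y_0),\qquad Z=\{y\in Y_\infty(\Omega):\pi(y)=\xi\}.$$

Trivialize $\mathcal W_{\delta,\xi}$ by $s_0(\xi)$, which has norm $1$, and put $u_j=(s_j/s_0)(\xi)^\nu$. On $Z$ we have $h_j\equiv u_j \pmod p$. Evaluating at $y_0$ shows that the residues of $u_1,\dots,u_d$ are algebraically independent over $\overline{\mathbb F}_p$. It follows that all of $Z$ lies above $\eta$. It also follows that distinct monomials in $u_1,\dots,u_d$ are orthonormal over $\mathbb C_p$.

Fix a basis of $\mathcal W_{\tau,\xi}$. In the rest of the proof, $\|\cdot\|$ is the supremum over $Z$ of the coordinates in the chosen bases and their tensor products. By (2.1.1), Hecke operators act on functions on $Z$ with norm at most $1$. Scale $f$ so that $\|f\|\le1$, and fix $m$ with $\|tf\|>|p|^m$.

**Step 2. Forms that are nearly constant on $Z$.** View $W$ as a representation of $M$, and put $w=\dim W$. For large $b$, the bundle $\mathcal W_{W\otimes\delta^b}$ has global sections $v_1,\dots,v_w$ that form a basis at $\xi$. We use this basis.

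By Lemma 2.2.1 there is a level $K$, which we take to be uniform, such that at each $x\in\Xi_K$ each $v_i$ is approximated to within $|p|^m$, for this basis, by an element of the fiber over $\mathscr H(x)$. The ring of rational functions on $Y_K$ is finite over $\mathbb C_p(\mathbb P^d)$. So it is dense in $\prod_{x\in\Xi_K}\mathscr H(x)$. Hence there are rational sections $E_i'$ of $\mathcal E_{W\otimes\delta^b}$ on $\overline Y_K$ with $\|E_i'-v_i(\xi)\|\le|p|^m$.

The poles of the $E'_i$ map into a hypersurface of $\mathbb P^d$. So there is a homogeneous polynomial $\Phi$ of Gauss norm $1$ such that all the $\Phi(h)E_i'$ are regular. Put
$$E_i=\Phi(h)^{p^m}E_i',\qquad q=\Phi(u)^{p^m}.$$
Then $|q|=1$, we have $E_i\in\mathcal M(K,W\otimes\delta^{b'})$ for some $b'$, and
$$E_i\equiv q\,v_i(\xi)\pmod{p^m}\quad\text{on }Z .$$
None of these choices involves $r$.

**Step 3. Counting holomorphic forms.** Fix $r$ and $k$. For $I\in\{1,\dots,w\}^r$, let $E_I$ and $v_I$ be the corresponding tensor products of the $E_i$ and of the $v_i(\xi)$. For $\alpha\in\mathbb Z_{\ge0}^{d+1}$ with $|\alpha|=k$, put
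$$F_{I,\alpha}=f\otimes E_I\cdot h^{p^m\alpha}\in\mathcal S(K,\tau\otimes W^{\otimes r}\otimes\delta^l),\qquad l=rb'+\nu p^mk .$$

On $Z$, this form is congruent modulo $p^m$ to $f$ tensored with the constant vector $q^ru^{p^m\alpha}v_I$. By (2.1.1) and continuity,
$$tF_{I,\alpha}\equiv(tf)\otimes q^ru^{p^m\alpha}v_I\pmod{p^m}\quad\text{on }Z .$$

The vectors $q^ru^{p^m\alpha}v_I$ are orthonormal over $\mathbb C_p$. So any combination $\sum c_{I,\alpha}\,tF_{I,\alpha}$ with $\max|c_{I,\alpha}|=1$ has norm $\|tf\|>|p|^m$. Thus $t$ has rank at least $w^r\binom{k+d}{d}$ on this space of cusp forms.

**Step 4. Passage to Betti cohomology.** Let $\sigma$ be a representation of $M$ whose highest weights are dominant for $G$. Write $V(\sigma)$ for the representation of $G$ with $V(\sigma)^N\simeq\sigma$. For large $k$ put $V'=V(\tau\otimes\delta^{l-1})$. The character of $W^{\otimes r}$ is invariant under the Weyl group of $G$, so Weyl's character formula gives
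$$V'\otimes W^{\otimes r}\simeq V(\tau\otimes W^{\otimes r}\otimes\delta^{l-1})$$
once $k$ is large. By (F2) and Step 3, the rank of $t$ on $H^d(Y_K,V'\otimes W^{\otimes r})$ is at least $w^r\binom{k+d}d$.

Among the positive roots, exactly the $d$ roots in $N$ pair nontrivially with $\delta$. By Weyl's dimension formula, $\dim V'=c_\tau l^d+O(l^{d-1})$ for a constant $c_\tau>0$. So, for fixed $r$ and $k\to\infty$,
$$\frac{w^r\binom{k+d}d}{\dim(V'\otimes W^{\otimes r})}\longrightarrow\frac1{d!\,c_\tau(\nu p^m)^d}.$$
The limit is independent of $r$, and we take $c$ to be half of it. ∎

## 3. Density and congruences

### 3.1. Comparison of Hecke algebras

Let $J_{\rm sc}(V)\subset\widehat{\mathbb T}$ be the common annihilator of the spaces $H_n(V)$.

**Theorem 3.1.1.** *We have*
$$J_{\rm sc}(V)=J_{\rm gen}=J_{\rm hol}.$$
*This ideal $J$ is stable under $t\mapsto t^\vee$. Every classical eigensystem extends to $\widehat{\mathbb T}$, and $J$ is the intersection of their kernels. Under (H), $J$ is also the annihilator of $\bigoplus_{i,m}\widetilde H^i_c(\mathbb Z/p^m)$.*

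This implies Theorem B. Indeed, $\mathbb T^S(U^p)=\widehat{\mathbb T}/J$, and by Lemma 1.2.1 the ideal $J_{\rm sc}(V)$ is an intersection of kernels of eigensystems of the required kind.

*Proof.* **Step 1. The three ideals.** Proposition 1.2.2, applied to a constant sequence, gives $J_{\rm sc}(V)\subset J_{\rm gen}$.

Suppose that $t\in J_{\rm gen}\setminus J_{\rm hol}$, and take $K$ and $c$ from Proposition 2.4.1. Each $V'$ there is defined over a finite extension of $\mathbb Q_p$. Restricting scalars to $\mathbb Q_p$ multiplies rank and dimension by the same factor. For large $r$ we then contradict Proposition 1.3.2 with $\epsilon<c$. Hence $J_{\rm gen}\subset J_{\rm hol}$.

Finally, Lemma 1.2.1 and Proposition 2.3.1 give $J_{\rm hol}\subset J_{\rm sc}(V)$.

**Step 2. Duality.** Consider the eigensystems in the image of $H^d_c(Y_U,V')\to H^d(Y_U,V')$, for all $U$ and $V'$. They vanish on $J$ by Proposition 2.3.1. They include those of $H_n(V)$ by Lemma 1.2.1. So $J$ is the intersection of their kernels. By Poincaré duality this set of eigensystems is stable under the involution, and hence so is $J$.

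Poincaré duality and Serre duality now extend Proposition 2.3.1 to $H^i(Y_U,V')$ and to $H^i(\overline Y_U,\mathcal E_\tau)$. So $J$ is the intersection of the kernels of all classical eigensystems.

**Step 3. Torsion.** Assume (H). Scholze's theorem [Sch15, Thm. IV.3.1] says that each element of $\widetilde H^i_c(\mathbb Z/p^m)$ is killed by all Hecke operators that are $p$-adically small enough on a suitable finite collection of spaces of holomorphic cusp forms of tame level $U^p$. (It is written there for subgroups of $\mathrm{Sp}_{2g}$; the proof is the same for $\mathrm{GSp}_{2g}$.) Thus $J=J_{\rm hol}$ kills these groups.

Conversely, suppose that $t$ kills them all. The Pontryagin dual of $\widetilde H$ is $\varinjlim_m\widetilde H^d_c(\mathbb Z/p^m)$, so $t^\vee$ kills $\widetilde H$. Then $t^\vee\in J$, and so $t\in J$. ∎

### 3.2. Congruences modulo $p^m$

**Theorem 3.2.1.** *Let $\mathfrak a\subset\widehat{\mathbb T}$ be an open ideal containing $J$. For all large $n$, the map $\mathbb T^S\to\widehat{\mathbb T}/\mathfrak a$ factors through $\mathbb T_n(V)$. In particular, Theorem A holds.*

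*Proof.* Otherwise, for infinitely many $n$, there is $T_n\in\mathbb T^S\setminus\mathfrak a$ that kills $H_n(V)$. Since $\mathfrak a$ is open and $\widehat{\mathbb T}$ is compact, the $T_n$ have a cluster point outside $\mathfrak a$. By Proposition 1.2.2 and Theorem 3.1.1, this point lies in $J\subset\mathfrak a$, a contradiction.

For parts (1) and (2) of Theorem A, take $\mathfrak a$ to be the kernel of $\theta\bmod p^m$, respectively the annihilator of $B$. These ideals contain $J$ by Theorem 3.1.1.

For part (3), the Hochschild–Serre spectral sequence shows that $J$ acts nilpotently on $H^i_c(Y_U,\mathbb F_p)$. By duality the same holds for $H^i(Y_U,\mathbb F_p)$. So the given eigensystem factors through $\mathbb T_n(V)$ for large $n$. This algebra is finite and flat over $\mathbb Z_p$, so the eigensystem lifts to characteristic zero. ∎

**Remark 3.2.2.** In [FS21, §3.1] it is pointed out that the congruences obtained there need not come from single eigenforms. In fixed weight this cannot be remedied, already for $\mathrm{GL}_2$. The following argument is presumably known to experts.

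Let $f$ be a newform of weight $2$ and level prime to $p$, with absolutely irreducible residual representation. Suppose that, for each $m$, there is a weight $2$ eigenform $g_m$ that is supercuspidal at $p$ and congruent to $f$ modulo $p^m\overline{\mathbb Z}_p$ at almost all primes. By Carayol's theorem [Car94], the Galois representations of $g_m$ converge to that of $f$ in suitable bases.

Their restrictions at $p$ therefore converge inside an affinoid of the framed local deformation space. By [BC08, Thms. B and C], the de Rham locus with the given Hodge–Tate weights is Zariski closed in this affinoid, and the inertial type is constant on each of its finitely many connected components. So $g_m$ has trivial inertial type at $p$ for large $m$, which is impossible.

## References

[Ax70] J. Ax, *Zeros of polynomials over local fields—the Galois action*, J. Algebra 15 (1970).

[BC08] L. Berger and P. Colmez, *Familles de représentations de de Rham et monodromie $p$-adique*, Astérisque 319 (2008).

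[BL93] S. Bosch and W. Lütkebohmert, *Formal and rigid geometry I*, Math. Ann. 295 (1993).

[Bor81] A. Borel, *Stable real cohomology of arithmetic groups II*, in Manifolds and Lie groups, Birkhäuser, 1981.

[BP21] G. Boxer and V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.

[Car94] H. Carayol, *Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet*, Contemp. Math. 165 (1994).

[Cho12] P. Chojecki, *Density of crystalline points on unitary Shimura varieties*, arXiv:1206.1250.

[DDMS99] J. Dixon, M. du Sautoy, A. Mann and D. Segal, *Analytic pro-$p$ groups*, 2nd ed., Cambridge, 1999.

[DLLZ23] H. Diao, K.-W. Lan, R. Liu and X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[EP20] M. Emerton and V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

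[Fal83] G. Faltings, *On the cohomology of locally symmetric Hermitian spaces*, Lecture Notes in Math. 1029 (1983).

[Fra98] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. Éc. Norm. Supér. 31 (1998).

[FS21] J. Fintzen and S. W. Shin, *Congruences of algebraic automorphic forms and supercuspidal representations*, with appendices by V. Paškūnas and R. Beuzart-Plessis, Camb. J. Math. 9 (2021).

[Han17] D. Hansen, *Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality*, J. reine angew. Math. 730 (2017).

[Har79] M. Harris, *$p$-adic representations arising from descent on abelian varieties*, Compositio Math. 39 (1979).

[Har90] M. Harris, *Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes*, J. Differential Geom. 32 (1990).

[Lan16] K.-W. Lan, *Vanishing theorems for coherent automorphic cohomology*, Res. Math. Sci. 3 (2016).

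[LP26] K.-W. Lan and L. Pan, *Some vanishing results for the rational completed cohomology of Shimura varieties*, arXiv:2603.27932.

[Mum77] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[Nat26] A. Nath, *Canonical subgroups and perfectoid Shimura varieties*, arXiv:2612.42188.

[Pan26] L. Pan, *Completed cohomology of Hilbert modular varieties below middle degree*, arXiv:2609.27310.

[PS16] V. Pilloni and B. Stroh, *Cohomologie cohérente et représentations galoisiennes*, Ann. Math. Qué. 40 (2016).

[RC22] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.

[Sch15] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).

[Sch18] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[Wit24] J. Witaszek, *Relative semiampleness in mixed characteristic*, Duke Math. J. 173 (2024); arXiv:2106.06088.
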